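\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{Path-Reporting Distance Oracles for Directed Graphs with Stretch $(2+\epsilon)k$, Size $O(n^{1+1/k})$ and Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \textbf{path-reporting distance oracle} (\textbf{PRDO}) stores an $n$-vertex weighted graph and answers a query $(u,v)$ with an approximately shortest path $P$, in time $O(q+|P|)$. The overhead $q$ is its query time.

For undirected graphs, Elkin and Shabat \cite{ES23} obtained stretch $O(k)$, query time $O(\log\log k)$ and size $O(\lceil\frac{k\log\log n}{\log n}\rceil n^{1+1/k})$. Chechik and Zhang \cite{CZ24} reduced the size to $O(n^{1+1/k})$, with stretch $12k$. For directed graphs, where stretch refers to the roundtrip distance, Chechik and Lifshitz \cite{CL26} recently obtained stretch $4k-5$, size $O(kn^{1+1/k})$ and query time $O(\log\log k)$.

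We show that for every constant $\epsilon>0$ and every $k\geq k_0(\epsilon)$, every weighted \textit{directed} graph has a PRDO with stretch $(2+\epsilon)k$, size $O(n^{1+1/k})$ and query time $O(1)$. This improves the latter oracle in all three parameters. It also improves the oracles of \cite{ES23,CZ24} and removes their assumption that the graph is undirected. Under the girth conjecture, the coefficient $2$ is best possible. For $k=\log n$ the oracle has linear size, logarithmic stretch and constant query time.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

A distance oracle replaces the distance matrix of a graph by a smaller structure that gives approximate answers. It is \textbf{path-reporting} if it can also list a path that attains its estimate. Its \textbf{size} is counted in words, its \textbf{stretch} is its worst approximation ratio, and its \textbf{query time} excludes a constant amount of work per reported edge.

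For undirected graphs, Thorup and Zwick \cite{TZ01} built a PRDO with stretch $2k-1$, size $O(kn^{1+1/k})$ and query time $O(k)$. The query time was lowered to $O(\log k)$ in \cite{WN13} and to $O(\log\log k)$ in \cite{CL26}. If only estimates are needed, stretch $2k-1$ is possible with size $O(n^{1+1/k})$ and constant query time \cite{C15}. Under the girth conjecture of Erd\H{o}s, this size does not allow a smaller stretch for any fixed $k$ (see \cite{TZ01}).

The bound $kn^{1+1/k}$ is never below $n\log n$, and several works \cite{ENW16,EP15,NS24} paid in stretch or in query time to obtain smaller PRDOs. Elkin and Shabat \cite{ES23} reached logarithmic stretch with size $O(n\log\log n)$ and small query time. Chechik and Zhang \cite{CZ24} then reached it with linear size.

In a directed graph, any approximation of the distances $d(u,v)$ determines reachability, and so needs $\Omega(n^2)$ bits. Following Cowen and Wagner \cite{CW00}, one approximates the \textbf{roundtrip distance} $\rho(u,v)=d(u,v)+d(v,u)$. A PRDO then has stretch $t$ if the paths that it reports for $(u,v)$ and $(v,u)$ have total weight at most $t\cdot\rho(u,v)$. An undirected graph is the special case in which every edge is present in both directions.

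Roditty, Thorup and Zwick \cite{RTZ08} gave spanners and oracles for this setting, and Cen, Duan and Gu \cite{CDG20} improved the spanners. The best directed PRDOs are those of Chechik and Lifshitz \cite{CL26}. They have size $O(kn^{1+1/k})$, and either stretch $2k-1$ with expected query time $O(kn^{1/k})$, or stretch $4k-5$ with query time $O(\log\log k)$. Thus fast queries have cost a factor of $2$ in the stretch, and all these oracles have size $\Omega(n\log n)$.

\subsection{Our Results}

We remove both losses, and make the query time constant.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is $k_0$ such that for all $k\geq k_0$, every $n$-vertex directed graph with nonnegative weights has a PRDO with stretch $(2+\epsilon)k$, size $O(n^{1+1/k})$ and worst-case query time $O(1)$. The hidden constants depend only on $\epsilon$.
\end{theorem}

Using $\max\{k,k_0\}$ in place of $k$ gives stretch $(2+\epsilon)k+O(1)$ for all $k\geq1$. The guarantee holds for each direction separately: the reported $u\to v$ path has weight at most $(1+\frac\epsilon2)k\cdot\rho(u,v)$. In an undirected graph this is $(2+\epsilon)k\cdot d(u,v)$. All reported paths lie in one subgraph with $O(n^{1+1/k})$ edges, so the oracle is an \textit{interactive spanner} in the sense of \cite{ES23}. Table \ref{table} compares the bounds.

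Theorem \ref{thm:main} does not reach stretch exactly $2k-1$, and for small $k$ the oracles of \cite{TZ01,CL26} have better stretch. We do not know whether the loss of $\epsilon k$ can be avoided in directed graphs with constant query time. We make no attempt to optimize the construction time or the dependence on $\epsilon$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
Directed? & Stretch & Size & Query Time & Paper\\ \hline
No & $2k-1$ & $kn^{1+1/k}$ & $\log\log k$ & \cite{TZ01,CL26}\\ \hline
No & $(4+\epsilon)k$ & $\lceil\frac{k\log\log n\cdot\log^{(3)}n}{\log n}\rceil n^{1+1/k}$ & $\log k$ & \cite{ES23}\\ \hline
No & $O(k)$ & $\lceil\frac{k\log\log n}{\log n}\rceil n^{1+1/k}$ & $\log\log k$ & \cite{ES23}\\ \hline
No & $12k$ & $n^{1+1/k}$ & $\log\log k$ & \cite{CZ24}\\ \hline
Yes & $2k-1$ & $kn^{1+1/k}$ & $kn^{1/k}$ & \cite{CL26}\\ \hline
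Yes & $4k-5$ & $kn^{1+1/k}$ & $\log\log k$ & \cite{CL26}\\ \hline
\textbf{Yes} & \boldmath$(2+\epsilon)k$ & \boldmath$n^{1+1/k}$ & \boldmath$1$ & \textbf{This paper}, $k\geq k_0(\epsilon)$\\ \hline
\end{tabular}
\caption{Path-reporting distance oracles. Sizes and query times are up to constant factors, and $\epsilon$ is a constant.}\label{table}
\end{table}

\section{A Technical Overview}

\subsection{Size $O(n^{1+1/k})$}

We begin with a hierarchy of overlapping roundtrip balls, in which a vertex belongs to $n^{O(1/k)}$ leaves in expectation. It is a directed analogue of the clan embeddings of Filtser and Le \cite{FL21}. Its centers are chosen by density and its radii are truncated exponential variables, as in \cite{B96,B04,ABN06}. A query is answered through the center of a low cluster that contains both vertices.

Shortest-path trees in all the clusters would cost a factor of $\log n$ in the size. We instead buy paths from the centers of the children to the center of their parent, at random times. A path that meets a lower cluster $X$ is cut if another path entered $X$ much earlier, and it continues along that path after a detour through $X$. The hierarchy is built so that the radius of $X$ is proportional to the logarithm of the number of paths that $X$ can afford. The costs of the detours therefore telescope.

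Few paths now enter each cluster, but two directed shortest paths may still cross many times. Three of them cannot. Bodwin \cite{Bod17} used this observation to count the edges of directed distance preservers, extending the branching events of \cite{CE05}. We use it to count words, by describing each path through references to earlier ones. This yields stretch $O(k)$ with the desired size and query time.

\subsection{Stretch $(2+\epsilon)k$}

The hierarchy has small stretch at every scale at which balls grow slowly, and a vertex sees fast growth at only a few scales. For these scales we build a separate oracle. It uses the exponential shifts of Miller, Peng and Xu \cite{MPX13} (see \cite{EN17} for their use in spanners) to partition the vertices into cells of radius about $k$. Each vertex must be connected to about $n^{1/k}$ adjacent cells. In a directed graph a connection is a cycle, possibly with many edges, and we cannot store all these cycles.

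We group the cycles by their number of vertices and by the value of the shifted distance function. Where a group grows slowly, ball growing covers it. Elsewhere, a ball contains far more vertices than there are cells near it. Then it suffices to store the connections of a sparse sample, and to lead each vertex to the sample by one-way paths.

\subsection{Organization}

Section \ref{sec:prelim} contains definitions and tools, some of which are proved in Appendices A and B. Section \ref{sec:hier} builds the hierarchy, and Section \ref{sec:pres} stores its paths. Section \ref{sec:single} gives the oracle for one scale. Section \ref{sec:prdo} proves Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We treat each strongly connected component of the input separately. We assume that $n$ exceeds a suitable constant, which depends on $\epsilon$ where $\epsilon$ is present; otherwise we store all shortest paths. As in \cite{TZ01,ES23}, a reported path may repeat vertices.

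\subsection{Roundtrip Balls and Carvings}

For $U\subseteq V$, let $d_U$ and $\rho_U$ be the distance and the roundtrip distance in $G[U]$, and let $B_U(c,r)=\{z\in U:\rho_U(c,z)\leq r\}$. A set $X$ has \textbf{radius} at most $r$ around $c$ if $X=B_X(c,r)$. This holds for $X=B_U(c,r)$, since this ball contains every closed path of $G[U]$ through $c$ of weight at most $r$. A \textbf{double tree} consists of shortest-path trees into and out of one vertex.

A \textbf{carving} of a set $Y$ starts with $U_1=Y$. Its $j$-th step chooses $c_j\in U_j$ and $r_j\geq0$, and removes the \textbf{core} $B_{U_j}(c_j,r_j)$ to obtain $U_{j+1}$. The set left at the end is the \textbf{remainder}. For $x\geq0$, the \textbf{$x$-cluster} of step $j$ is $B_{U_j}(c_j,r_j+2x)$. The \textbf{$x$-home} of $v\in Y$ is the $x$-cluster of the first step $j$ with $v\in B_{U_j}(c_j,r_j+x)$. If there is no such step, it is the remainder.

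\begin{fact}\label{fact:home}
A closed path of $G[Y]$ through $v$ of weight at most $x$ lies in the $x$-home of $v$.
\end{fact}
\begin{proof}
If the first core that meets the path is that of step $i$, then the path lies in $U_i$, and so $v\in B_{U_i}(c_i,r_i+x)$. Hence no vertex of the path is removed before the home of $v$ is formed. Now apply the triangle inequality.
\end{proof}

The next lemma is standard ball growing \cite{AP90,RTZ08}.

\begin{lemma}\label{lem:cover}
For $x>0$ and an integer $h\geq1$, every set $Y$ has a carving with empty remainder whose $x$-clusters have radius at most $2hx$ and total size at most $|Y|^{1+1/h}$.
\end{lemma}
\begin{proof}
Take any $c$ in the current set $U$, and let $r=2ix$ for the least $i\geq0$ with $|B_U(c,2(i+1)x)|\leq|Y|^{1/h}|B_U(c,2ix)|$. Then $i<h$, and the cores are disjoint.
\end{proof}

\subsection{Interactive Structures}

Each of our structures answers a query $(u,v)$ in constant time, either by giving up or with an \textbf{estimate}. In the latter case it can list a $u\to v$ path $P$ of weight at most the estimate, in time $O(1+|P|)$, using only edges that it stores. It \textbf{serves} $(u,v)$ \textbf{within} $x$ if the estimate is at most $x$. We may always query a constant number of structures and keep the least estimate.

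\begin{definition}
An \textbf{$\alpha$-oracle} is a structure that serves every pair $(u,v)$ within $\alpha\cdot\rho(u,v)$. It is a PRDO with stretch $2\alpha$ and constant query time.
\end{definition}

A word holds a weight or an $O(\log n)$-bit integer. The following tasks have solutions with linear size and constant worst-case query time on the word RAM:
\begin{enumerate}
\item static dictionaries \cite{FKS84};
\item lowest common ancestors and level ancestors in a tree \cite{BF00,BF04};
\item predecessor and successor search among $\log^{O(1)}n$ integers, and the most significant bit of an integer \cite{FW93};
\item finding an element of a static set of integers in a query interval, if one exists \cite{ABR01}.
\end{enumerate}

Call a graph \textbf{$n$-bounded} if it has at most $n$ vertices and integer weights in $[1,n^6]$. Its finite roundtrip distances are at most $n^8$. The following reduction uses contraction, as in \cite{RTZ08,PRSTV18}, and is proved in Appendix A.

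\begin{lemma}\label{lem:weights}
Let $n\geq2$ and $\alpha,f\geq1$. Suppose that for every $N$, every strongly connected $n$-bounded graph with $N$ vertices has an $\alpha$-oracle of size $Nf$. Then every strongly connected graph with $N\leq n$ vertices and nonnegative weights has a $(1+\frac6n)\alpha$-oracle of size $O(Nf)$.
\end{lemma}

From Section \ref{sec:hier} on, $G$ is $n$-bounded and has $N$ vertices.

\begin{definition}
A \textbf{path system} is a forest of in-trees and out-trees whose nodes are mapped to vertices of $G$. A \textbf{route} is a directed path in the forest. Each arc represents a path of $G$ between the images of its ends. This path is given either as one edge, or as the concatenation of the paths of at most two routes. These definitions must not be circular. The size of the system is its number of nodes.
\end{definition}

\begin{lemma}\label{lem:system}
A path system can be stored in linear space so that, given the ends of a route, the weight of its path $P$ is found in constant time and $P$ is listed in time $O(1+|P|)$.
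\end{lemma}

\subsection{Two Counting Lemmas}

Lemma \ref{lem:system} and the two lemmas below are proved in Appendix B. The first of the two is a form of the argument of \cite{Bod17}.

\begin{lemma}\label{lem:triples}
Consider sequences, each consisting of distinct elements of a set $Z$, such that no two of them have three common elements in the same order. If at most $T$ triples of sequences have a common element, then the total length of the sequences is at most $2|Z|+8T$.
\end{lemma}

A \textbf{clock} is an exponential random variable with mean $1$, viewed as the time at which it rings.

\begin{lemma}\label{lem:arrival}
Finitely many items have independent clocks. At each time, some of the items that have not yet rung are \textbf{eligible}. The eligible set is determined by the past and only shrinks. An \textbf{arrival} is the ringing of an eligible item. If $t_1$ is the time of the first arrival and $F\geq1$, then the number of arrivals up to time $Ft_1$ is stochastically dominated by a geometric variable with mean $F$.
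\end{lemma}

\section{A New Hierarchy of Covers}\label{sec:hier}

Let $K=400$, $\ell=\lceil3\ln n\rceil$ and $\sigma=\ell^{16}$, and let $\kappa\geq64K$ be a parameter. A \textbf{hierarchy} is a rooted tree whose nodes carry vertex sets. We use one letter for a node and its set. Each internal node $Y$ has positive parameters $\Delta(Y),m(Y),\tau(Y)$, and we put $\lambda(Y)=\Delta(Y)/\kappa$. Every internal node satisfies (H1), and every internal node other than the root also satisfies (H2).
\begin{description}
\item[(H1)] $e^{m(Y)/2}\leq\tau(Y)\leq e^{m(Y)}\leq n$, and every ball of $G[Y]$ of radius $\Delta(Y)/4$ has at most $\tau(Y)$ vertices.
\item[(H2)] $|Y|\leq e^{m(Y)}$, and $Y$ has radius at most $\Delta(Y)$ around a center $c_Y$.
\end{description}

The children of $Y$ are the $\lambda(Y)$-clusters of a random carving. Let $R=\Delta(Y)/K$. In each step, with current set $U$, choose $c$ to maximize $b=|B_U(c,R/4)|$. The step is \textbf{dense} if $b\geq e^{m(Y)/2}$, and then $r_0=R/4$. Otherwise it is \textbf{sparse}, and $r_0=0$. Let
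\[p=\frac{|B_U(c,r_0)|}{2\tau(Y)}\leq\frac12~,\]
and draw the radius $r\in[r_0,r_0+R/8]$ with density proportional to $p^{16r/R}$. The new child is $X=B_U(c,r+2\lambda(Y))$, with $c_X=c$ and $p_X=p$. Its parameters are
\begin{align*}
\text{dense step:}&\quad m(X)=m(Y)~,&&\tau(X)=b~,\\
\text{sparse step:}&\quad m(X)=\max\Big\{\ln|X|,\ \frac{r+2\lambda(Y)}{R}\,m(Y)\Big\}~,&&\tau(X)=e^{m(X)}~,
\end{align*}
and in both cases $\Delta(X)=R\cdot m(X)/m(Y)$. Thus
\begin{equation}\label{eq:ratio}
\frac{\Delta(X)}{m(X)}=\frac1K\cdot\frac{\Delta(Y)}{m(Y)}~.
\end{equation}

Note that $r+2\lambda(Y)\leq r_0+R/4$. After a dense step, $X$ satisfies (H1) by the choice of $c$, and (H2) because $|X|\leq\tau(Y)$. After a sparse step, both hold by definition, and $|X|\leq b$ gives $m(X)\leq m(Y)/2$. In both cases $\tau(X)\leq\tau(Y)$ and $\Delta(X)\leq\Delta(Y)/K$.

If $e^{m(X)}\leq\sigma$, then $X$ is a \textbf{small leaf}. Otherwise it is carved in turn. We also allow a deterministic rule that stops carvings early. A nonempty remainder $W$ then becomes a leaf child, with $p_W=1$. The children of a node cover it. So if $\Lambda$ denotes the total size of the leaves and the depth is at most $\ell$, then
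\begin{equation}\label{eq:total}
\sum_X|X|\leq(\ell+1)\Lambda~.
\end{equation}
We say that the construction has \textbf{cost} at most $g$ if $\sum\ln(1/p_X)\leq g$ along every root-to-leaf path, in every outcome.

For a strongly connected $G$ with $N>\sigma$, the \textbf{complete hierarchy} has root $V$, with $\Delta=n^9$, $\tau=N$ and $m=\ln N$, and never stops early. Its root satisfies (H2) as well.

\begin{lemma}\label{lem:complete}
The complete hierarchy has depth at most $\ell$ and cost $O(\log n)$. Also,
\[\E\sum_Xe^{m(X)/2}\leq3n^{K/\kappa}\,\E\sum_X|X|~.\]
\end{lemma}
\begin{proof}
From depth $2\ln n$ on we have $\Delta<1$, so balls are singletons, all steps are sparse, and $m$ at least halves at each level. This bounds the depth. A dense step adds $\ln2+\ln\frac{\tau(Y)}{\tau(X)}$ to the cost, and a sparse step adds at most $\ln2+m(Y)$. Since $\tau$ and $m$ never increase, and $m$ at least halves at each sparse step, the cost is at most $\ell+3\ln n$.

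For the root and for dense steps, $e^{m(X)/2}\leq|X|$. In a sparse step $\ln\frac1p\geq m(Y)/2$, so given the past, $r\,m(Y)/R$ is dominated by an exponential variable of rate $8$. Also $\lambda(Y)m(Y)/R\leq\frac K\kappa\ln n$. Hence, given the past, $\E e^{m(X)/2}\leq\E|X|+2n^{K/\kappa}\leq3n^{K/\kappa}\E|X|$. Sum over the steps.
\end{proof}

We will also need narrower clusters around the same cores. For $\kappa'\geq\kappa$, define subsets $Y[\kappa']\subseteq Y$ from the top down. For the root, it is the whole set. For a child $X$ of $Y$, it is the intersection of $Y[\kappa']$ with the $(\Delta(Y)/\kappa')$-cluster of the step that created $X$, or with $X$ if $X$ is the remainder. Thus $Y[\kappa]=Y$.

\begin{lemma}\label{lem:copies}
Suppose that the cost is at most $g$, where $g\geq1$. Let $a=32K/\kappa'$ and $M=e^{7ag}$, and let $z$ be a vertex of the root.
\begin{enumerate}
\item The expected number of leaves $L$ with $z\in L[\kappa']$ is at most $M$.
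\item For $\kappa'=\kappa$, with probability at least $1/M$ exactly one leaf contains $z$.
\item For $\kappa'=\kappa$, with probability at least $1-n^{-2}$ only $O(M^2\log n)$ leaves contain $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a step in the carving of $Y$ with $z\in U$, and condition on the past. Let $x=\Delta(Y)/\kappa'$, so that $32x/R=a\leq\frac12$. The probability that $r\geq r_0+y$ equals $\psi(y)=(p^{16y/R}-p^2)/(1-p^2)$, clipped to $[0,1]$. We have
\[\psi(y-2x)=p^{-a}\psi(y)+\frac{(p^{-a}-1)p^2}{1-p^2}~,\]
and the last term is at most $\frac43ap^{3/2}\ln\frac1p\leq ap$. Therefore
\begin{equation}\label{eq:step}
\Pr[z\text{ is in the $x$-cluster}]\leq p^{-a}\Pr[z\text{ is in the core}]+ap~.
\end{equation}
The left side is zero unless $\rho_U(c,z)\leq R$, so we need only consider such steps. Their balls $B_U(c,r_0)$ are disjoint subsets of $B_Y(z,5R/4)$. By (H1), their values of $p$ sum to at most $1$. Note also that the depth is at most $3g$, since $p\leq\frac12$ in every step.

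(1) Multiply (\ref{eq:step}) by $p^a$ and sum over the steps. The vertex $z$ lies in exactly one core or in the remainder. So if $z\in Y[\kappa']$, the expected sum of $p_X^a$ over the children $X$ with $z\in X[\kappa']$ is at most $1+a$. Let $\pi_L\geq e^{-g}$ be the product of the values $p_X$ on the path to a leaf $L$. By induction on the depth, the expected sum of $\pi_L^a$ over the leaves with $z\in L[\kappa']$ is at most $(1+a)^{3g}$. Their expected number is thus at most $e^{4ag}$.

(2) Sum (\ref{eq:step}) over the steps up to the first one whose cluster contains $z$. If $z$ is in the core of that step, or if there is no such step, then exactly one child $X$ contains $z$. Hence $\E[\mathbf 1\{\text{one child $X$ contains }z\}\,p_X^{-a}]\geq1-a$. By induction, $\E[\mathbf 1\{\text{one leaf $L$ contains }z\}\,\pi_L^{-a}]\geq(1-a)^{3g}\geq e^{-6ag}$. Now use $\pi_L^{-a}\leq e^{ag}$.

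(3) A \textit{token} is a leaf that contains $z$, or an unfinished carving whose current set contains $z$. Its \textit{value} is the expected number of leaves containing $z$ that it produces. The proof of (1) applies from any such state, so all values lie in $[1,M]$. In one \textit{round}, take a token and continue its construction, following $z$, until it splits into two tokens or becomes a leaf. In the second case, retire it.

The number of retired tokens plus the total value of the others is a martingale. It starts at no more than $M$, and changes by at most $2M$ in a round. After $t$ rounds it is at least $t/2$, since the number of retirements exceeds the number of splits by at most one. By Azuma's inequality, for $t\geq2M$ the process lasts $t$ rounds with probability at most $\exp(-(t/2-M)^2/(8M^2t))$. This is at most $n^{-2}$ for some $t=O(M^2\log n)$. Each leaf that contains $z$ is retired in a round of its own.
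\end{proof}

\section{A New Interactive Preserver for Hierarchies}\label{sec:pres}

We now store short paths inside all the nodes of a hierarchy, in space that is essentially the total size of its leaves.

\begin{theorem}\label{thm:pres}
Fix a hierarchy of depth at most $\ell$ in which every internal node $X$ satisfies (H2) and $e^{m(X)}>\sigma$. There is a structure of size
\[O\Big(\Lambda+\frac1\ell\sum_{X\text{ internal}}e^{m(X)/2}\Big)\]
with the following property. Given an internal node $C$, vertices $u,v$, and for each of them a leaf below $C$ that contains it, it serves $(u,v)$ within $6\Delta(C)$.
\end{theorem}
\begin{proof}
We build routes \textit{to} the centers. The same construction in the reversed graph gives routes \textit{from} the centers, and together they form one path system.

For an internal node $C$, let $own(C)$ be the union of its leaf children. Then $\sum_C|own(C)|\leq\Lambda$. For $z\in C$, define $o_C(z)=C$ if $z\in own(C)$. Otherwise let $o_C(z)=o_X(z)$, where $X$ is the first child of $C$ that contains $z$. The sets
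\[Z(C,X)=\{z\in C:o_C(z)=X\}\subseteq own(X)\]
partition $C$. Put $F(X)=e^{m(X)/12}$.

\paragraph{Buying paths.}
We process the internal nodes from the top down. Let $G_C$ be $G[C]$ with the following \textbf{shortcuts} added. Whenever $x,y\in C$ appear in this order on a path bought by a proper ancestor of $C$, add an arc $(x,y)$ with the weight of the subpath between them. Bought paths are regarded as paths of the graphs $G_C$, with shortcuts unexpanded.

For each internal child $X$ of $C$, let $Q_X$ be a shortest $c_X\to c_C$ path in $G_C$, with the fewest arcs among such paths. Give these paths independent clocks. When the clock of $Q_X$ rings, $C$ \textbf{buys} the prefix of $Q_X$ that ends at the first vertex $z$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $z=c_C$;
\item[(ii)] $z$ is an inner vertex of a path that $C$ bought earlier;
\item[(iii)] $z$ lies in a blocked set $Z(C,X')$.
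\end{enumerate}
Here the \textbf{inner} vertices of a path are all but its last one. A path \textbf{enters} a set if it has an inner vertex in it. For $X'\neq C$, if $Z(C,X')$ is first entered at time $t_1$, then it is \textbf{blocked} from time $F(X')t_1$ on. The set $Z(C,C)$ is never blocked.

There are at most $|C|\leq e^{m(C)}$ clocks. With probability at least $\frac12$ they all lie in $[e^{-2m(C)},e^{m(C)}]$, and we condition on this event.

\paragraph{The total length of the bought paths.}
Let $q(C,X)$ be the number of paths of $C$ that enter $Z(C,X)$, for $X\neq C$. The set of vertices at which a path must stop only grows with time. So Lemma \ref{lem:arrival} applies, where a path is eligible if it would enter $Z(C,X)$ when bought now. The conditioning at most doubles expectations, and hence $\E\,q(C,X)^3=O(F(X)^3)$. Let $q(X)$ be the sum of $q(C,X)$ over the at most $\ell$ proper ancestors $C$ of $X$. Since $e^{m(X)}>\ell^{16}$,
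\begin{equation}\label{eq:q}
\E\,q(X)^3=O\big(\ell^3e^{m(X)/4}\big)=O\big(e^{m(X)/2}/\ell\big)~.
\end{equation}

Every arc of $G_C$ is an arc or a path, of the same weight, in the graph of the parent of $C$. So for any proper ancestor $C'$, distances in $G_{C'}$ are at most those in $G_C$. Suppose that a path of $C'$ and a path of $C$ both contain $x,y,z$ in this order. Then $G_C$ has a shortcut $(x,z)$ whose weight is the $x\to z$ distance in $G_{C'}$. Using it would reduce the number of arcs in the path of $C$ without increasing its weight, a contradiction. Also, paths of the same node have disjoint sets of inner vertices.

Fix $X$. For each proper ancestor $C$ and each path of $C$ that enters $Z(C,X)$, list its inner vertices in $Z(C,X)$. By Lemma \ref{lem:triples}, these $q(X)$ lists have total length at most $2|own(X)|+8q(X)^3$. The paths of $X$ itself have at most $|own(X)|$ inner vertices in $Z(X,X)$. Summing over $X$ counts every inner vertex of every bought path. There is at most one last vertex per internal node $X$, and $1\leq e^{m(X)/2}/\ell$. By (\ref{eq:q}), we can fix the clocks so that the total length is within the claimed size.

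\paragraph{The path system.}
For each $C$ we build an in-tree $T_C$. Its nodes are the positions on the paths bought by $C$, and a root that is mapped to $c_C$. Consecutive positions are joined by an arc. It represents an edge or, in the case of a shortcut, a route along a path of an ancestor. The last position $z$ of a path is attached according to the reason for stopping.
\begin{enumerate}
\item[(i)] An arc with an empty path leads to the root.
\item[(ii)] An arc with an empty path leads to the position of $z$ on the earlier path.
\item[(iii)] A \textbf{detour} arc leads to an inner vertex $z^*\in Z(C,X')$ of the first path that entered this set. It represents the routes from $z$ to $c_{X'}$ and from $c_{X'}$ to $z^*$, defined next. Note that $z,z^*\in own(X')$.
\end{enumerate}
In cases (ii) and (iii) we move to an earlier path, so $T_C$ is a tree. Let $link(X)$ be the route from the first position of $Q_X$ to the root.

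One more in-tree $T$ has a node $[C]$ for each internal node $C$, mapped to $c_C$, and a node $(z,C)$ for each $z\in own(C)$, mapped to $z$. For an internal child $X$ of $C$, the arc $[X]\to[C]$ represents $link(X)$. If $z=c_C$, an arc with an empty path leads from $(z,C)$ to $[C]$. Otherwise let $(z,y)$ be the first edge of a shortest $z\to c_C$ path in $G[C]$. This edge is represented by an arc from $(z,C)$ to $(y,o_C(y))$.

We claim that whenever $X$ is $C$ or a descendant of $C$, and $z\in own(X)$, there is a route from $(z,X)$ to $[C]$ of weight at most $3\Delta(C)$. We prove this for both directions together, by induction on the height of $C$. The induction also shows that the definitions are not circular, since a shortcut expands only into edges and shortcuts of higher nodes.

Consider a link to $c_C$. Along it the clock of the current path never increases, and a detour through $X'$ divides it by at least $F(X')$. Hence $\sum m(X')/12\leq3m(C)$, where the sum is over the detours. By (\ref{eq:ratio}), $\sum\Delta(X')\leq36\Delta(C)/K$. The distance to $c_C$ in $G_C$ is at most $\Delta(C)$ at the start, and each arc of a bought path reduces it by the weight of that arc. A detour has weight at most $6\Delta(X')$ by induction, and it raises this distance by at most $2\Delta(X')$ by (H2). So the link has weight at most $(1+288/K)\Delta(C)$.

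If $X\neq C$, the route first reaches a child of $C$, with weight at most $3\Delta(C)/K$, and then takes a link. The total is at most $2\Delta(C)$. If $X=C$, the route follows a shortest path of $G[C]$, of weight at most $\Delta(C)$, until it reaches $c_C$ or leaves $own(C)$. If it leaves, the previous case applies. This proves the claim.

The parents of the two given leaves identify nodes for $u$ and $v$ in the two directions. We answer with the routes from $u$ to $c_C$ and from $c_C$ to $v$, using Lemma \ref{lem:system}.
\end{proof}

\section{A New Single-Scale Oracle}\label{sec:single}

In this section $0<\epsilon\leq\frac1{100}$ and $\delta=\epsilon^2/100$, and $k$ is a real number with $10/\delta^2\leq k\leq\log_2n$. Put
\[D=n^{1/k}~,\qquad J=\lceil\epsilon k\rceil~,\qquad J'=J+1+8\delta k~.\]
Then $2\leq D\leq n^{\delta/10}$. Constants hidden by $O_\epsilon$ depend on $\epsilon$, and all others are absolute.

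\begin{theorem}\label{thm:single}
For every $n$-bounded graph with $N$ vertices and every $s>0$, there is a structure of size $O_\epsilon(ND^{1+\epsilon})$ that serves every pair with $\rho(u,v)\leq s$ within $(1+O(\epsilon))ks$.
\end{theorem}

We measure weights in units of $s$. Choose one shortest path for each ordered pair that has one, so that subpaths of chosen paths are chosen. For distinct $x,y$ with $\rho(x,y)\leq1$, the \textbf{loop} of $x,y$ is the closed path formed by their two chosen paths. The \textbf{graph of a family of loops} is the unweighted undirected graph that joins two vertices if they lie on a common loop of the family.

The first ingredient leads every vertex to a given set, using not many more loops than its distance to the set requires.

\begin{lemma}\label{lem:escape}
Let $H'=(V',E')$ be the graph of a family of loops, and let $S\subseteq V'$ be within $H'$-distance $J+1$ of every vertex. There is a path system of size $O(D|V'|)$ with a route from each $x\in V'$ to some $a\in S$, such that both the weight of the route and $d_{H'}(x,a)$ are at most $J'$. The same holds for routes from $S$.
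\end{lemma}
\begin{proof}
By symmetry we consider routes to $S$. The \textit{level} of a vertex is its $H'$-distance to $S$. For each $x$ of level $h\geq1$, fix a loop of the family through $x$ and a vertex $x'$ of level $h-1$. Its part from $x$ to $x'$ is a \textit{leg} of level $h$. A leg has weight at most $1$, and its vertices have level $h-1$ or $h$. It consists of at most three chosen shortest paths, which we call \textit{segments}. Let $Q_x$ be the path that follows legs from $x$ to $S$. It has at most $3(J+1)$ segments, and visits each vertex $O(1)$ times.

Give the paths $Q_x$ independent clocks. Call a time $t$ \textit{early} if $t<n^{-3\delta}$, and \textit{late} otherwise. When its clock rings, buy $Q_x$ up to its first blocked vertex, or entirely if there is none. As before, inner vertices are those at any position but the last. Let $t(z)$ be the first time at which a path with inner vertex $z$ is bought. The vertex $z$ is \textit{blocked} at an early time $t$ if $t\geq n^\delta t(z)$, and at a late time $t$ if $t\geq D\,t(z)$. The blocked set only grows, so Lemma \ref{lem:arrival} applies to the paths that enter any fixed set. With positive probability all of the following hold, and we fix such clocks.
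\begin{enumerate}
\item[(a)] All clocks lie in $[n^{-2},2\ln n]$. This fails with probability at most $2/n$.
\item[(b)] There are at most $4|V'|n^{-3\delta}$ early paths. This fails with probability at most $\frac14$.
\item[(c)] The late bought paths have total length $O(D|V'|)$. Indeed, those with inner vertex $z$ are bought before time $D\,t(z)$, so their expected number is at most $D$. With a suitable constant, (c) fails with probability at most $\frac14$.
\item[(d)] Each early path shares an inner vertex with $O(n^\delta\log n)$ earlier paths. Indeed, the set of its inner vertices is one of at most $n^3$ vertex sets of prefixes of the paths $Q_x$. If the path is bought at time $t$, this set was first entered after time $t/n^\delta$. Lemma \ref{lem:arrival} and a union bound over these sets show that (d) fails with probability at most $1/n$.
\end{enumerate}

The route of $x$ follows the bought part of $Q_x$. Whenever the current path was cut at a blocked vertex $z$, the route \textit{switches} to an inner occurrence of $z$ on the path bought at time $t(z)$. By (a), at most $1+\log_D(2n^{3\delta}\ln n)$ switches leave a late path, and at most $2/\delta$ leave an early one. So there are at most $4\delta k$ switches. A switch raises the level of the current leg by at most one, and passing to the next leg of a path lowers it by one. Hence the route reaches $S$ after at most $J+1+8\delta k=J'$ legs or parts of legs. This gives both bounds.

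It remains to store the routes. Late paths are stored edge by edge. The bought segments of early paths are processed in order of time, and in order along each path. For each segment choose a shortest subsequence of \textit{stops}, containing both its ends, with the following property: two consecutive stops are either joined by an edge of the segment, or are stops of an earlier segment, in the same order. In the second case the two subpaths coincide, and we represent this part by a route along the earlier segment.

By minimality, no two segments have three common stops in the same order. Drop the last stop of each segment. Charge each triple of segments that still have a common stop to the latest of their paths. By (b) and (d), the number of such triples is
\[O\big(|V'|n^{-3\delta}\cdot(n^\delta\log n)^2\cdot J^3\big)=O(|V'|)~.\]
The number of segments is also $O(|V'|)$. By Lemma \ref{lem:triples} there are $O(|V'|)$ stops.

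Finally, the target of a switch must be a stored position. If $t(z)$ is early, take the first processed segment that has $z$ as an inner vertex. It belongs to the path bought at time $t(z)$. The vertex $z$ is one of its stops, since a skipped vertex is an inner vertex of an earlier segment. The stored positions, with an empty arc for each switch, thus form the required path system.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Let $H$ be the graph of all loops, on the whole vertex set. Distinct $x,y$ are adjacent in $H$ exactly when $\rho(x,y)\leq1$.

\paragraph{Cells and types.}
Each vertex $c$ draws an independent exponential shift $\xi_c$ of rate $\ln D$. Define
\[\phi(x)=\max_c\big(\xi_c-d_H(c,x)\big)~,\qquad L_j(x)=\{c:\xi_c-d_H(c,x)\geq\phi(x)-j\}~.\]
The maximizer is almost surely unique, and we call it the \textbf{center} of $x$. The function $\phi$ is nonnegative, and changes by at most $1$ along an edge of $H$. Given the other shifts, $\Pr[c\in L_j(x)]$ is at most $D^j$ times the probability that $c$ is the center of $x$. So $\E|L_j(x)|\leq D^j$. Some shift exceeds $k+2$ with probability at most $\frac14$. We may therefore fix shifts that are at most $k+2$ and satisfy
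\begin{equation}\label{eq:lists}
\sum_x|L_j(x)|\leq4ND^j\qquad\text{for }j\in\{1,J'+4\}~.
\end{equation}

Let $V_c=\{z:c\in L_1(z)\}$, and store a double tree of $c$ in $G[V_c]$. The total size is $O(ND)$. Suppose that $x\neq c$ has center $c$. Then $d_H(c,x)\leq k+2$. The next vertex $y$ on a shortest $H$-path from $x$ to $c$ has center $c$ and $\phi(y)=\phi(x)+1$. Every vertex $z$ on the loop of $x,y$ satisfies
\[\xi_c-d_H(c,z)\geq\phi(y)-1=\phi(x)\geq\phi(z)-1~,\]
so this loop lies in $V_c$. By induction, $\rho_{V_c}(x,c)\leq k+2$.

The \textbf{type} of a vertex $x$ with center $c$ is the pair $(c,\lfloor d_{V_c}(x,c)/(\epsilon k)\rfloor)$. Each center has $O(1/\epsilon)$ types. If $x,y$ have the same type, the double tree gives an $x\to y$ path of weight
\begin{equation}\label{eq:type}
d_{V_c}(x,c)+d_{V_c}(c,y)\leq\rho_{V_c}(y,c)+\epsilon k\leq(1+\epsilon)k+2~.
\end{equation}

\paragraph{Demands.}
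A \textbf{demand} is a pair $(v,\theta)$ such that $v$ has an $H$-neighbor $u$ of type $\theta$ with $\phi(u)\geq\phi(v)$. Fix one such \textit{witness} $u$, and associate the loop of $v,u$ with the demand. The center of $\theta$ lies in $L_1(v)$, so there are $O(ND/\epsilon)$ demands. We \textbf{settle} a demand by recording a path from $v$ to some vertex of type $\theta$, and a path from some vertex of type $\theta$ to $v$. Each will consist of at most two routes and have weight $O(\epsilon k)$.

This suffices. If $u\neq v$ and $\rho(u,v)\leq1$, then $(v,\mathrm{type}(u))$ or $(u,\mathrm{type}(v))$ is a demand. We find it in a dictionary, and complete one of its paths by (\ref{eq:type}).

Partition the demands into \textbf{groups}, according to $\lfloor\phi(v)\rfloor$ and to the power $t$ of $n^\delta$ such that the loop has at least $t$ and fewer than $tn^\delta$ vertices. A vertex lies on loops of $O(1/\delta)$ groups. On all the loops of one group, $\phi$ varies by at most $3$. We handle each group separately.

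\paragraph{Slow growth.}
For a loop of an unsettled demand, let $A_0$ be its vertex set. Let $A_{j+1}$ be the union of the unsettled loops of the group that meet $A_j$. Suppose that $|A_{j+1}|\leq D^{1+\epsilon}|A_j|$ for some $j<J$. Then store a double tree of $G[A_{j+1}]$, which has radius at most $J+1$ around a vertex of $A_0$. It settles all demands whose loops meet $A_j$, by paths to and from their witnesses. Repeat this as long as possible. After such a step no unsettled loop meets $A_j$, so the sets $A_j$ of different steps are disjoint. Over all groups, these trees have size $O_\epsilon(ND^{1+\epsilon})$.

\paragraph{Fast growth.}
Let $H'=(V',E')$ be the graph of the loops of the group that remain. It is a subgraph of $H$. Every vertex of $V'$ has at least $tD^{(1+\epsilon)J}$ vertices within $H'$-distance $J+1$. Sample each vertex with probability $\pi=\min\{1,3\ln n/(tD^{(1+\epsilon)J})\}$. By a union bound and Markov's inequality, some outcome $S$ is within $H'$-distance $J+1$ of every vertex and satisfies
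\begin{equation}\label{eq:sample}
\sum_{a\in S}|L_{J'+4}(a)|\leq2\pi\sum_{x\in V'}|L_{J'+4}(x)|~.
\end{equation}
Apply Lemma \ref{lem:escape} in both directions. Over all groups this takes space $O_\epsilon(ND)$.

For each $a\in S$ and each type $\theta$ that occurs within $H'$-distance $J'+1$ of $a$, choose a vertex $u$ of type $\theta$ within this distance. Store paths $a\to u$ and $u\to a$ edge by edge, along at most $J'+1$ loops of the group. They have weight at most $J'+1$, and $O(J'tn^\delta)$ edges. Now every remaining demand $(v,\theta)$ is settled. Its route to $S$ ends at a vertex $a$ within $H'$-distance $J'+1$ of its witness, so $a$ stores a path to a vertex of type $\theta$. The total weight is at most $2J'+1=O(\epsilon k)$. The other direction is symmetric.

To count these paths, note that $\phi(u)\geq\phi(a)-3$, since both vertices belong to loops of the group. Hence the center of $\theta$ lies in $L_{J'+4}(a)$. By (\ref{eq:sample}) and (\ref{eq:lists}), the number of stored edges over all groups is
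\[O_\epsilon\Big(ND^{J'+4}\cdot\frac{\log n}{D^{(1+\epsilon)J}}\cdot J'n^\delta\Big)=O_\epsilon\big(Nn^{10\delta-\epsilon^2}\log^2n\big)=O_\epsilon(N)~.\]
Here the factor $t$ has cancelled, and we used $D^{J'+4-J}\leq n^{9\delta}$ and $D^{\epsilon J}\geq n^{\epsilon^2}$.
\end{proof}

\section{A New Path-Reporting Distance Oracle}\label{sec:prdo}

\subsection{An Oracle with Stretch $O(k)$}

\begin{theorem}\label{thm:rough}
There is an absolute constant $C_0\geq1$ such that for every real $k\geq1$, every strongly connected $n$-vertex graph with nonnegative weights has a $C_0k$-oracle of size $O(n^{1+1/k})$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:weights}, it suffices to build an $O(\kappa)$-oracle of size $O(Nn^{O(1/\kappa)})$ for an $n$-bounded graph, and to let $\kappa$ be a large constant times $k$.

We first do this for a strongly connected graph with at most $\sigma$ vertices. If $n^{1/\kappa}\geq\sigma$, store all shortest-path trees. Otherwise $\kappa=\Omega(\log n/\log\log n)$. By Lemma \ref{lem:weights}, with $\sigma$ in place of $n$, we may assume that nonzero roundtrip distances lie in $[1,\sigma^8]$. This range is covered by $O(1)$ powers $x$ of $\sqrt{\ln n}$. For each of them apply Lemma \ref{lem:cover} with $h=\lceil\log_2\sigma\rceil$, and store the homes and a double tree for each cluster. The size is linear. A query tries all homes of $v$. By Fact \ref{fact:home}, it is served within $O(\sqrt{\log n}\log\sigma)\rho(u,v)=O(\kappa)\rho(u,v)$.

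Now let $N>\sigma$. Build a complete hierarchy, the structure of Theorem \ref{thm:pres}, and the above oracle for every leaf. Let $M=n^{O(1/\kappa)}$ be the value in Lemma \ref{lem:copies} for $\kappa'=\kappa$. By that lemma, Lemma \ref{lem:complete} and (\ref{eq:total}), the expected size is $O(NMn^{K/\kappa})$. Each vertex $v$ stores the leaf $L(v)$ that is reached from the root by moving from each node $Y$ to the $\lambda(Y)$-home of $v$.

Given $(u,v)$, let $C$ be the deepest \textit{internal} ancestor of $L(v)$ that contains $u$. We query Theorem \ref{thm:pres} at $C$, and also the oracle of $L(v)$ if $u\in L(v)$. If $\rho(u,v)>\lambda(C)$, the first answer is within $6\Delta(C)\leq6\kappa\rho(u,v)$. Otherwise, since $\lambda$ decreases down the tree, Fact \ref{fact:home} shows that a shortest closed path through $u,v$ lies in the next node on the way to $L(v)$. By the choice of $C$ this node is $L(v)$, and the second answer is within $O(\kappa)\rho(u,v)$.

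To find $C$, number the leaves in depth-first order. Among the leaves that contain $u$, find the nearest ones to $L(v)$ on each side, allowing $L(v)$ itself. Their lowest common ancestors with $L(v)$ determine $C$ and a leaf below $C$ that contains $u$. This takes constant time if $u$ lies in $\log^{O(1)}n$ leaves.

If $M\leq\ln n$, then by Lemma \ref{lem:copies}(3) this holds for all $u$ with probability at least $1-1/n$. If $M>\ln n$, build $\lceil2M\ln n\rceil=O(M^2)$ independent copies of the structure. By Lemma \ref{lem:copies}(2), with probability at least $1-1/n$ every $u$ lies in a single leaf of some copy. As in \cite{MN06}, $u$ stores the index of that copy, and the query uses it. In both cases, by Markov's inequality, some outcome also has size $O(NM^3n^{K/\kappa})$.
\end{proof}

\subsection{An Oracle with Stretch $(2+\epsilon)k$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
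Let $\epsilon\leq\frac1{100}$, let $k_0(\epsilon)\leq k\leq\log_2n$ be real, and let $D=n^{1/k}$. We build a $(1+O(\epsilon))k$-oracle of size $O_\epsilon(ND^{1+O(\epsilon)})$ for a strongly connected $n$-bounded graph. The theorem follows from Lemma \ref{lem:weights}, after replacing $k$ by $\min\{(1+O(\epsilon))k,\log_2n\}$ and rescaling $\epsilon$.

\paragraph{Construction.}
Put $\kappa=k/6$ and $\kappa'=k/\epsilon$, and write $\lambda'(Y)=\Delta(Y)/\kappa'$. An \textbf{instance} is a triple $(Z,\Delta,\tau)$ such that every ball of $G[Z]$ of radius $\Delta/4$ has at most $\tau$ vertices. The first instance is $(V,n^9,n)$.

An instance with $\tau\leq n^{2\epsilon}$ is \textit{final}. For it, apply Lemma \ref{lem:cover} with $x=\epsilon K\Delta/k$ and $h=\lfloor k/(8\epsilon K)\rfloor$. The clusters have total size $|Z|D^{O(\epsilon)}$. Their radius is at most $\Delta/4$, so each has at most $n^{2\epsilon}$ vertices. Store the homes, and a $k$-oracle for each cluster $X$. By Theorem \ref{thm:rough} it has size $O(|X|^{1+C_0/k})=O(|X|D^{O(\epsilon)})$.

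For any other instance, build a hierarchy whose root is $Z$, with parameters $\Delta$, $\tau$ and $m=\ln\tau$. We use two stopping rules.
\begin{enumerate}
\item A node at depth $\lceil\epsilon\ln n\rceil$ is stopped before its first step.
\item Any other carving is stopped as soon as all balls of radius $R/4$ in its current set have at most $\tau n^{-\epsilon}$ vertices.
\end{enumerate}
Since $\tau n^{-\epsilon}\geq\sqrt\tau$ and $\tau>\sigma$, all steps are dense and all leaves are remainders. So $\Delta(Y)$ depends only on the depth of $Y$, and $e^{m(X)/2}\leq|X|$ for every internal node $X$ other than the root. The ratios $\tau(Y)/\tau(X)$ along a path multiply to at most $n^\epsilon$, so the cost is $O(\epsilon\ln n)$. By Lemma \ref{lem:copies}(1) and Markov's inequality, we can fix an outcome in which
\begin{equation}\label{eq:phase}
\sum_W|W|\leq3|Z|D^{O(\epsilon)}~,\qquad\sum_W|W[\kappa']|\leq3|Z|D^{O(\epsilon^2)}~,
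\end{equation}
where $W$ ranges over the leaves. Apply Theorem \ref{thm:pres} to the subtree of each internal child of the root. By (\ref{eq:total}), this takes space $O(\sum_W|W|)$. For each leaf $W$, with parent $Y$, do the following.
\begin{itemize}
\item Build the structure of Theorem \ref{thm:single} on $G[W]$, for each power $s$ of $1+\epsilon$ with $\lambda'(Y)<s\leq\lambda(Y)$. There are $O_\epsilon(1)$ such values.
\item If $W[\kappa']\neq\emptyset$, recurse on the instance $(W[\kappa'],\Delta(Y)/K,\tau')$. Here $\tau'=\tau$ under the first stopping rule, and $\tau'=\tau n^{-\epsilon}$ under the second.
\end{itemize}

\paragraph{Size.}
Each recursive call divides $\tau$ or $\Delta$ by at least $n^\epsilon$. When $\Delta<1$, the second rule stops the root at once, so $\tau$ is divided. The recursion therefore has depth $O(1/\epsilon)$. By the second bound in (\ref{eq:phase}), the sets $Z$ of all instances have total size $O_\epsilon(ND^{O(\epsilon)})$. By the first bound, the same holds for all leaves. By Theorem \ref{thm:single}, the total size is $O_\epsilon(ND^{1+O(\epsilon)})$. We also store the $C_0k$-oracle of Theorem \ref{thm:rough} for the whole graph, in space $O(ND)$.

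\paragraph{Query and stretch.}
Let $u\neq v$ and $\rho=\rho(u,v)$. Let $\hat\rho\leq2C_0k\rho$ be the sum of the estimates of the $C_0k$-oracle for $(u,v)$ and $(v,u)$. If $\hat\rho\leq k\rho$, its answer is good enough. Otherwise $\rho\in[\hat\rho/(2C_0k),\hat\rho/k)$. We run the following descent for each of the $O_\epsilon(1)$ powers $s$ of $1+\epsilon$ in $[\hat\rho/(2C_0k),(1+\epsilon)\hat\rho/k]$, and return the best of all answers. A run gives up if a lookup fails. It suffices to analyse a run with $\rho\leq s\leq(1+\epsilon)\rho$. Let $P$ be a shortest closed path through $u$ and $v$.

The descent starts at the root of the first instance. At an internal node $Y$ there are three cases.
\begin{enumerate}
\item If $s\leq\lambda'(Y)$, make a \textit{narrow move}, to the child that comes from the $\lambda'(Y)$-home of $v$. If this child is a leaf $W$, continue in the instance of $W[\kappa']$.
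\item If $\lambda'(Y)<s\leq\lambda(Y)$, make a \textit{wide move}, to the $\lambda(Y)$-home of $v$. If this child is a leaf $W$, query its structure for the scale $s$.
\item If $s>\lambda(Y)$, query Theorem \ref{thm:pres} at $Y$.
\end{enumerate}
In a final instance, query the oracle of the home of $v$.

Since $\Delta$ decreases, all narrow moves precede all wide ones. By Fact \ref{fact:home}, $P$ lies in the current node $Y$, and it lies in $Y[\kappa']$ as long as only narrow moves were made. Whenever an instance $(Z,\Delta,\tau)$ is entered, $P$ lies in $Z$ and
\[s\leq\epsilon K\Delta/k\leq\Delta/\kappa~.\]
So case 3 never occurs at a root, and in a final instance $P$ lies in the home of $v$. The pair is thus served within $k\rho$ in a final instance, within $(1+O(\epsilon))ks$ in case 2, and within $6\Delta(Y)=k\lambda(Y)<ks$ in case 3.

\paragraph{Query time.}
A descent visits $O(1/\epsilon)$ instances. In each instance, $v$ stores the leaf that it would reach by narrow moves alone. The narrow moves of the descent end at an ancestor of this leaf whose depth is determined by $s$. So one level-ancestor query performs all of them. There are $O_\epsilon(1)$ wide moves, since $\lambda/\lambda'=6/\epsilon$ and each move divides $\Delta$ by $K$.

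For each vertex of an instance, store the depth-first numbers of the leaves that contain it in the structure of \cite{ABR01}. This finds, in constant time, a leaf below a given node that contains a given vertex, as case 3 requires. If $v$ lies in just one child of $Y$, the target of a wide move is an ancestor of such a leaf. If $v$ lies in several children of $Y$, we keep the target in a dictionary. The number of such nodes $Y$ is smaller than the number of leaves that contain $v$. All of this takes space $O(\sum_W|W|)$, and the query time is $O_\epsilon(1)$.
\end{proof}

\appendix

\section{Appendix A}

This appendix removes the dependence on the edge weights.

\begin{proof}[Proof of Lemma \ref{lem:weights}]
Let $G_{\leq t}$ consist of the edges of weight at most $t$. For $u\neq v$, let $b=b(u,v)$ be the least $t$ for which $u,v$ are strongly connected in $G_{\leq t}$. Then $b\leq\rho(u,v)\leq2nb$.

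We first show how to list, using space $O(N)$, a simple $u\to v$ path in $G_{\leq b}$. The singletons and the distinct strong components of all the graphs $G_{\leq t}$ form a tree with $O(N)$ nodes. Consider a component that first appears at threshold $t$. Contracting its children leaves a strongly connected graph with edges of weight at most $t$. Store a double tree of this graph.

Given $u,v$, find their lowest common ancestor and its children $X_u\ni u$ and $X_v\ni v$. Follow the in-tree from $X_u$ until the first node that is an ancestor of $X_v$ in the out-tree, and then descend to $X_v$. This visits no child twice. Complete the path recursively inside each visited child. The result is simple, and takes constant time per edge. If $b=0$, this path answers the query with estimate $0$.

For each integer $i$, obtain $G^i$ from $G_{\leq n^{i+3}}$ by contracting the strong components of $G_{\leq n^{i-3}}$, and replace each weight $w$ by $\lceil w/n^{i-2}\rceil+2$. This graph is $n$-bounded. Build an $\alpha$-oracle for each of its strong components with at least two vertices. For each residue $j$ modulo $6$, form the tree of the singletons and the distinct strong components of the graphs $G_{\leq n^t}$ with $t\equiv j$. Each component that received an oracle is a different node of one of these six trees, and its vertices are the children of that node. The total size is therefore $O(Nf)$.

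Let $n^i<b\leq n^{i+1}$. The index $i$ is stored at the lowest common ancestor of $u,v$ in the first tree. The vertices $u,v$ lie in different vertices of one strong component of $G^i$, and ancestor queries in the appropriate tree find these in constant time. Since $\rho(u,v)\leq n^{i+3}$, a shortest closed path through $u,v$ survives in $G^i$, and it has at most $2n$ edges. So their roundtrip distance in $G^i$ is at most
\[\frac{\rho(u,v)}{n^{i-2}}+6n\leq\Big(1+\frac6n\Big)\frac{\rho(u,v)}{n^{i-2}}~.\]
We return $n^{i-2}$ times the estimate of the oracle. To list the path, cross each contracted vertex by the simple path described above, whose weight is at most $n^{i-2}$. A path with $h\geq1$ edges needs $h+1\leq2h$ such crossings, and the additive $2$ in the weights pays for them.
\end{proof}

\section{Appendix B}

This appendix proves the remaining lemmas of Section \ref{sec:prelim}.

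\begin{proof}[Proof of Lemma \ref{lem:system}]
Contract every arc whose path is empty, keeping a pointer from each node to its contracted image. Delete empty routes from the definitions. Then go over the arcs in the order in which they are defined. If an arc is defined by a single route with a single arc, give it the definition of that arc. Now every arc is an edge, or expands into at least two arcs. So the recursive expansion of a route with path $P$ involves $O(1+|P|)$ arcs. The arcs of a route are found by following parent pointers from its lower end, with a stack in the case of an out-tree. Each node also stores the weight of the route between it and its root. The weight of any route is a difference of two such values.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:triples}]
We show that three sequences have at most $8$ common elements. Suppose that they have $9$, and number these in the order of the first sequence. The second sequence has no increasing subsequence of length $3$ on them. By the Erd\H{o}s--Szekeres theorem it has a decreasing one of length $5$. On these five elements, the third sequence has a monotone subsequence of length $3$. This agrees with the first or with the second sequence, a contradiction.

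If $z$ lies in $j_z$ sequences, it follows that $\sum_z\binom{j_z}3\leq8T$. Since $j\leq2+\binom j3$ for every integer $j\geq0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:arrival}]
Let $R(t)$ be the number of eligible items at time $t$, and let $I(t)=\int_0^tR(x)\,dx$. The clocks are memoryless, so given the past, arrivals occur at rate $R(t)$. By the time-change theorem for point processes \cite{Bre81}, the images of the arrival times under $I$ form an initial part of a Poisson process of rate $1$. Since $R$ does not increase, $I$ is concave, and so $I(Ft_1)\leq F\cdot I(t_1)$. The number of arrivals up to time $Ft_1$ is therefore at most the number of points of this Poisson process in $[0,F\xi]$, where $\xi$ is its first point. Given $\xi$, the latter number is one plus a Poisson variable with mean $(F-1)\xi$. Averaging over the exponential variable $\xi$ gives the geometric distribution with mean $F$.
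\end{proof}

\end{document}
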